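\documentclass[11pt,twoside,reqno]{amsart}

\usepackage{amsmath, amssymb, amsthm, enumitem}
\usepackage{hyperref}

\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\numberwithin{equation}{section}

\newcommand{\ddb}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\Sb}{\overline{S}}

\begin{document}

\title{Negative Scalar Curvature in Every K\"ahler Class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
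We prove that on a compact K\"ahler manifold which is not uniruled and has $c_1\neq 0$, every K\"ahler class contains a metric whose scalar curvature is negative at every point. No stability hypothesis is needed. The scalar curvature can even be bounded above in terms of the volume of the canonical bundle, with a constant that is optimal in every projective birational class. This answers the negative-sign case of a question of G. Brown for all non-uniruled manifolds, and examples show that the answer changes for uniruled ones. The method also shows that on any compact K\"ahler manifold an integral upper bound on scalar curvature can be improved to a pointwise one within the same class. Consequently, negative scalar curvature passes to arbitrary modifications and ramified covers.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Overview} All metrics in a K\"ahler class $\alpha$ on a compact complex $n$-fold $X$ have the same average scalar curvature
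\[\Sb(\alpha) = -2\pi n\,\frac{K_X\cdot\alpha^{n-1}}{\alpha^n}.\]
When the canonical bundle $K_X$ is pseudoeffective, this number is negative unless $c_1(X) = 0$. Our main result says that this sign can always be realized at every point at once.

\begin{mtheorem}[Main Theorem]\label{main}
Let $X$ be a compact K\"ahler manifold of complex dimension $n\geq 2$ with $K_X$ pseudoeffective, and let $\alpha$ be any K\"ahler class. Then $\alpha$ contains either a K\"ahler--Einstein metric, or a K\"ahler metric $\omega$ with
\begin{equation}\label{mainbound}
S(\omega) < -2\pi n\left(\frac{\vol(K_X)}{\alpha^n}\right)^{1/n}\quad\text{everywhere on } X.
\end{equation}
In particular, if $c_1(X)\neq 0$ in $H^2(X,\mathbb R)$, then every K\"ahler class on $X$ contains a metric of negative scalar curvature.
\end{mtheorem}

In the K\"ahler--Einstein case the two sides of \eqref{mainbound} are equal. The hypothesis on $K_X$ means exactly that $X$ is not uniruled, by \cite{BDPP} for projective manifolds and by W. Ou \cite{Ou} in general. So a compact K\"ahler manifold is uniruled, or has a Ricci-flat metric in every class, or has a metric of negative scalar curvature in every class.

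G. Brown \cite{Bro} proved that the sign of scalar curvature survives the blowup of a point. He then asked whether the sign of the total scalar curvature of a class can always be attained pointwise \cite[Question 7.6]{Bro}. For the positive sign the answer is no, already on ruled surfaces (see \cite{Sha}). Theorem~\ref{main} says that the answer is yes on every non-uniruled manifold. It also gives the following characterization, in which we write
\[\sigma(\alpha) := \inf_{\omega\in\alpha}\max_X S(\omega)\ \geq\ \Sb(\alpha).\]

\begin{mtheorem}\label{bir}
Let $X$ be a projective manifold of dimension $n\geq 2$, and let $Y$ range over the projective manifolds birational to $X$. The following are equivalent.
\begin{enumerate}
\item $X$ is not uniruled.
\item Every K\"ahler class on every $Y$ has nonpositive total scalar curvature.
\item Every K\"ahler class on every $Y$ contains a metric of nonpositive scalar curvature.
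\end{enumerate}
When they hold, taking the supremum over all $Y$ and all K\"ahler classes $\beta$ on $Y$ gives
\[\sup\ \sigma(\beta)\,(\beta^n)^{1/n} = -2\pi n\vol(K_X)^{1/n}.\]
\end{mtheorem}

The equivalence of (1) and (2) is a known consequence of the minimal model program; compare \cite{HW}, \cite{CRS}. What is new is (3) and the formula, which shows that the constant in \eqref{mainbound} is sharp.

In Riemannian geometry, negative scalar curvature is unobstructed from dimension three on \cite{Aub1}, \cite{Loh}. For Hermitian metrics, X. Yang \cite{Yang} showed that negative Chern scalar curvature exists precisely when $-K_X$ is not pseudoeffective. These results use freedom, such as conformal change, that a K\"ahler class does not offer, and L. Ni and F. Zheng \cite{NZ} remarked on how little is known in the K\"ahler case. The existence results we know of concern special manifolds or special classes. If $K_X$ is ample, the Calabi--Yau theorem \cite{Yau2} gives negative Ricci curvature in every class. If $K_X$ is nef, classes close to $K_X$ contain constant scalar curvature K\"ahler (cscK) metrics \cite{JSS}, \cite{SD1}, \cite{Song}. Negative scalar curvature persists under blowups with smooth centers and small exceptional divisors \cite{Bro}, \cite{MY}, \cite{SW1}, and cscK metrics on suitable birational models are studied in \cite{SD2}. Theorem~\ref{main} cannot be reached through cscK metrics, since J. Ross \cite{Ross} found classes without them on surfaces with $K_X$ ample. As for the constant, the integral inequality of B.-Y. Chen, Y. Xiong and L. Zhang \cite{CXZ} implies that every metric satisfies the non-strict form of \eqref{mainbound} at some point.

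Behind Theorem~\ref{main} is a flexibility of upper scalar curvature bounds that holds on all compact K\"ahler manifolds.

\begin{mtheorem}\label{flex}
Let $X$ be a compact K\"ahler manifold of dimension $n\geq 2$ with a K\"ahler class $\alpha$.
\begin{enumerate}
\item For every K\"ahler metric $\omega\in\alpha$ and every $s\in\mathbb R$,
\[\sigma(\alpha)\leq s + \frac{n+1}{\alpha^n}\int_X (S(\omega) - s)_+\,\omega^n.\]
\item If $\tau>0$ and $2\pi c_1(K_X) + \tau\alpha$ is pseudoeffective, then $\sigma(\alpha) < (n+1)\tau$.
\item If $\pi:Y\to X$ is a surjective holomorphic map from a compact K\"ahler manifold of dimension $n$, and $\beta$ is a K\"ahler class on $Y$, then
\[\limsup_{\epsilon\to 0^+}\sigma(\pi^*\alpha + \epsilon\beta)\leq\sigma(\alpha).\]
\end{enumerate}
\end{mtheorem}

Part (3) extends the negative-sign blowup theorem of \cite{Bro} to all modifications and ramified covers. Part (2) implies, for example, that every Fano manifold has a metric in $2\pi c_1$ with $S<n+1$; the average in this class is $n$.

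For the positive sign, Z. Sha \cite{Sha} characterized existence in a class by prescribing the measure $S(\omega)\omega^n$. As he points out, the convexity behind that approach is lost when the measure is negative. We instead solve a smoothed version of
\begin{equation}\label{form}
S(\omega + \ddb\phi) = f(v),
\end{equation}
where $v$ is the final velocity of the weak geodesic from $0$ to $\phi$, and $f$ is bounded and increasing. Equations of this kind, with $f$ linear, arise in the minimizing movement scheme for the K-energy \cite{Str}, \cite{BDL}. The closest work in method is T. Hisamoto's proof of Donaldson's conjecture on the Calabi functional \cite{His}, which couples a scalar curvature equation to an $\varepsilon$-subgeodesic and uses Leray--Schauder degree. Our homotopy is a variant of X. Chen's continuity path \cite{Ch3}, and we rely on the convexity theorem of Berman--Berndtsson \cite{BB} and the estimates of Chen--Cheng \cite{CC1}.

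The main point is the entropy bound. We let $f$ take very negative values, so that a solution of \eqref{form} can have $v<0$ only on a set of small volume. The negative part of $\phi$ is then controlled by an arbitrarily small multiple of the entropy. So, in effect, only nonnegative potentials have to be tested, and on these a positive current in $c_1(K_X)$ contributes with a favorable sign, however singular it is.

\subsection{Organization} Section 2 collects facts about energy functionals and geodesics. In section 3 we prove the entropy bound. In section 4 we solve the equation and obtain a variational formula for $\sigma(\alpha)$. Section 5 contains the proofs of Theorems \ref{main}, \ref{bir} and \ref{flex}. In section 6 we show that the negative-sign cases of both of Brown's questions fail on uniruled manifolds, and we list some open problems.

\subsection{Conventions} Manifolds are connected. We put $\Ric(\omega) = -\ddb\log\det g$, $S(\omega) = \tr_\omega\Ric(\omega)$ and $\Delta_\omega = \tr_\omega\ddb$, so $S$ is half the Riemannian scalar curvature. We write $\kappa = 2\pi c_1(K_X)$ and $\vol(K_X) = \limsup_m n!\,h^0(mK_X)/m^n$. A class is pseudoeffective if it contains a closed positive $(1,1)$-current. For real $x$ we set $x_\pm = \max(\pm x,0)$. Constants $C$ may change between lines, but never depend on the potential $\phi$.

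\section{The Functionals $\cM_s$ and Geodesics}

Fix a K\"ahler class $\alpha$ on $X$ and a metric $\omega\in\alpha$. Put $V = \alpha^n$, $\Sb = \Sb(\alpha)$ and $\rho = -\Ric(\omega)\in\kappa$. Let $\cH$ be the set of smooth functions $\phi$ with $\omega_\phi := \omega + \ddb\phi>0$. For $\phi\in\cH$ we write $\mu_\phi = \omega_\phi^n/V$, $\mu = \mu_0$ and $F_\phi = \log(\omega_\phi^n/\omega^n)$, and we denote by $\Delta_\phi$ and $\tr_\phi$ the operators of $\omega_\phi$. Then
\begin{equation}\label{scal}
S(\omega_\phi) = -\Delta_\phi F_\phi - \tr_\phi\rho.
\end{equation}

For a closed real $(1,1)$-current $\theta$, define
\[E(\phi) = \frac{1}{(n+1)V}\sum_{j=0}^n\int\phi\,\omega_\phi^j\wedge\omega^{n-j},\qquad E_\theta(\phi) = \frac1V\sum_{j=0}^{n-1}\int\phi\,\theta\wedge\omega_\phi^j\wedge\omega^{n-1-j},\]
\[H(\phi) = \int F_\phi\,d\mu_\phi\geq 0,\qquad N(\phi) = \int\phi_-\,d\mu_\phi,\qquad \cM_s = H + E_\rho + sE\quad(s\in\mathbb R).\]
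Here $H$ is the entropy, and $\cM_{\Sb}$ is Mabuchi's K-energy in the form given in \cite{Ch2}. Along a smooth path in $\cH$,
\begin{equation}\label{var}
\dot E = \int\dot\phi\,d\mu_\phi,\qquad \dot E_\theta = \frac nV\int\dot\phi\,\theta\wedge\omega_\phi^{n-1},\qquad \dot{\cM}_s = \int\dot\phi\,(s - S(\omega_\phi))\,d\mu_\phi.
\end{equation}
From the definitions and integration by parts, we have for $\zeta\in L^1(X)$
\begin{equation}\label{ids}
E_\omega(\phi) = (n+1)E(\phi) - \int\phi\,d\mu_\phi,\qquad E_{\ddb\zeta}(\phi) = \int\zeta\,d\mu_\phi - \int\zeta\,d\mu.
\end{equation}

The next lemma lets us pass from an arbitrary potential to a positive one at a cost measured by $N$.

\begin{Lemma}\label{energy}
Let $\phi\in\cH$, and let $\theta$ be a smooth closed form with $-\Lambda\omega\leq\theta\leq\Lambda\omega$. Then $\hat\phi := \log(1+e^\phi)$ is a positive element of $\cH$. Moreover, with $E = E(\phi)$ and $N = N(\phi)$,
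\begin{enumerate}[label=(\alph*)]
\item $E\geq -N$ and $E_\omega(\phi)\geq nE$;
\item $\max_X\phi_+\leq(n+1)(E+N) + C$;
\item $|E_\theta(\phi)|\leq(n+1)\Lambda(E+2N)$;
\item $|E(\hat\phi) - E(\phi)|\leq N+1$ and $|E_\theta(\hat\phi) - E_\theta(\phi)|\leq n\Lambda(N+1)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
The function $k(x) = \log(1+e^x)$ has $0<k'<1$ and $k''>0$, so
\[\omega_{k(\phi)} = (1-k')\omega + k'\omega_\phi + k''\sqrt{-1}\partial\phi\wedge\overline\partial\phi>0.\]
Let $\ell$ be a nonincreasing Lipschitz function and $\Theta$ a product of $n-1$ K\"ahler forms. For this $k$, and also for $k = 0$,
\[\int\ell(\phi)\,(\omega_\phi - \omega_{k(\phi)})\wedge\Theta = -\int\ell'(\phi)(1-k'(\phi))\sqrt{-1}\partial\phi\wedge\overline\partial\phi\wedge\Theta\geq 0.\]
Replacing one factor at a time, we get
\begin{equation}\label{mono}
\frac1V\int\ell(\phi)\,\omega^a\wedge\omega_{\hat\phi}^b\wedge\omega_\phi^{n-a-b}\leq\int\ell(\phi)\,d\mu_\phi.
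\end{equation}

Taking $\ell(x) = -x$ gives $E\geq\int\phi\,d\mu_\phi\geq -N$, and (a) follows using \eqref{ids}. The same choice gives $(n+1)E\geq\int\phi\,d\mu - nN$. Since $\max\phi\leq\int\phi\,d\mu + C$ by Green's formula, and $E+N\geq 0$, we obtain (b). For (c), write $|\phi| = \phi + 2\phi_-$ and use \eqref{mono} with $\ell(x) = x_-$. For (d), use the standard formula
\[E_\theta(\hat\phi) - E_\theta(\phi) = \frac1V\sum_{j=0}^{n-1}\int(\hat\phi - \phi)\,\theta\wedge\omega_{\hat\phi}^j\wedge\omega_\phi^{n-1-j}\]
and its analogue for $E$, together with $0\leq\hat\phi - \phi\leq\phi_- + 1$ and \eqref{mono}.
\end{proof}

We turn to geodesics. A continuous path $(U_r)_{r\in[0,1]}$ of functions on $X$ is a \emph{subgeodesic} if $(x,z)\mapsto U_{\operatorname{Re}z}(x)$ is plurisubharmonic with respect to the pullback of $\omega$ to $X\times\{0<\operatorname{Re}z<1\}$. By X. Chen's theorem \cite{Ch1} (see also \cite{Blo}), for $\phi\in\cH$ and $\epsilon>0$ there is a smooth path $\phi_r^\epsilon$ in $\cH$ from $0$ to $\phi$ with
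\begin{equation}\label{epsgeo}
\big(\ddot\phi^\epsilon_r - |\partial\dot\phi^\epsilon_r|^2_{\omega_{\phi^\epsilon_r}}\big)\,\mu_{\phi^\epsilon_r} = \epsilon\mu.
\end{equation}
As $\epsilon\to 0$ these paths converge in $C^1(X\times[0,1])$ to the \emph{weak geodesic} $\phi_r$. It is the largest subgeodesic with $U_0\leq 0$ and $U_1\leq\phi$, and it is convex in $r$. We denote its initial and final velocities, which are continuous functions, by
\[u = u[\phi] := \dot\phi_0,\qquad v = v[\phi] := \dot\phi_1.\]
The following facts are known; part (b) goes back to Berndtsson \cite{Ber}, and part (c) to \cite{Ch2}.

\begin{Lemma}\label{geo}
Let $\phi\in\cH$.
\begin{enumerate}[label=(\alph*)]
\item $\min\phi\leq u\leq\phi\leq v\leq\max\phi$.
\item The measures $u_*\mu$ and $v_*\mu_\phi$ on $\mathbb R$ are equal, and their mean is $E(\phi)$.
\item If $T$ is a closed positive $(1,1)$-current, then
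\[\frac nV\int u\,T\wedge\omega^{n-1}\leq E_T(\phi)\leq\frac nV\int v\,T\wedge\omega_\phi^{n-1}.\]
\item For every $s\in\mathbb R$,
\[\int u\,(s - S(\omega))\,d\mu\leq\cM_s(\phi)\leq\int v\,(s - S(\omega_\phi))\,d\mu_\phi.\]
\end{enumerate}
\end{Lemma}
\begin{proof}
The two inner inequalities in (a) come from convexity in $r$. The outer ones come from comparison with the subgeodesics $r\min\phi$ and $\phi + (r-1)\max\phi$.

If $k$ is smooth with bounded derivative, \eqref{epsgeo} and integration by parts give
\[\frac{d}{dr}\int k(\dot\phi^\epsilon_r)\,d\mu_{\phi^\epsilon_r} = \epsilon\int k'(\dot\phi^\epsilon_r)\,d\mu.\]
Letting $\epsilon\to 0$ proves that the measures in (b) agree. The case $k(x) = x$ and \eqref{var} identify the mean.

For (c), along $\psi = \phi^\epsilon_r$ we have
\[\frac{d^2}{dr^2}E_T(\psi) = \frac nV\int T\wedge\Big(\ddot\psi\,\omega_\psi^{n-1} - (n-1)\sqrt{-1}\partial\dot\psi\wedge\overline\partial\dot\psi\wedge\omega_\psi^{n-2}\Big).\]
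The form in parentheses is positive because $\ddot\psi\geq|\partial\dot\psi|^2$. So $E_T(\phi)$ lies between the derivatives at $r = 0$ and $r = 1$, and we let $\epsilon\to 0$.

For $s = \Sb$, part (d) is the convexity of the K-energy along weak geodesics together with the slope inequality at an endpoint \cite[Theorem 1.1 and Lemma 3.5]{BB}, applied to the geodesic and to its reverse. Other values of $s$ follow from (b).
\end{proof}

Let $\cH^2\subset C^2(X)$ be the open set of functions with $\omega_\phi>0$.

\begin{Lemma}\label{cont}
The map $\phi\mapsto v[\phi]$ extends to a continuous map $\cH^2\to C^0(X)$, and $v[\phi + c] = v[\phi] + c$ for constants $c$.
\end{Lemma}
\begin{proof}
The geodesic to $\phi + c$ is $\phi_r + rc$, which gives the second claim. Suppose $\phi = (1-\delta)\phi' + \delta\phi''$ with $\phi',\phi''\in\cH$ and $0<\delta<1$. The subgeodesic $(1-\delta)\phi'_r + \delta\phi''_r$ lies below $\phi_r$ and touches it at $r = 1$. Therefore
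\[v[\phi]\leq(1-\delta)v[\phi'] + \delta v[\phi''].\]
So for each $x\in X$ the function $\phi\mapsto v[\phi](x)$ is convex on $\cH$, and it is bounded by $\|\phi\|_{C^0}$ by Lemma~\ref{geo}(a). A convex function bounded by $M$ on a ball of radius $2R$ in a normed space is $(2M/R)$-Lipschitz on the concentric ball of radius $R$. We apply this in $C^\infty(X)$ with the $C^2$ norm. It shows that every point of $\cH^2$ has a neighborhood on whose smooth elements $v$ is Lipschitz with values in $C^0(X)$. The extension exists by density.
\end{proof}

\section{Estimates on the Entropy}

Jensen's inequality gives, for every continuous function $\psi$ and every $\phi\in\cH$,
\begin{equation}\label{jensen}
-\int\psi\,d\mu_\phi\leq H(\phi) + \log\int e^{-\psi}\,d\mu.
\end{equation}
The key observation of this section is that $N$ is negligible compared with $H$ once the final velocity is rarely negative.

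\begin{Lemma}\label{key}
For every $p>0$ there is $m>0$ such that every $\phi\in\cH$ with $\mu_\phi(\{v<0\})\leq m$ satisfies
\[pN(\phi)\leq H(\phi) + 1.\]
\end{Lemma}
\begin{proof}
We first claim that there is $m>0$ such that $\int e^{-p\psi}d\mu\leq 2$ for every $\omega$-plurisubharmonic function $\psi\leq 0$ with $\mu(\{\psi\neq 0\})\leq m$. If not, there are counterexamples $\psi_j$ with $\mu(\{\psi_j\neq 0\})\to 0$. For large $j$ they have supremum zero, so they lie in a compact subset of $L^1$. They converge to $0$ in measure, hence in $L^1$. Now we use the semicontinuity theorem of Demailly--Koll\'ar \cite[Theorem 0.2]{DK}: if plurisubharmonic functions $\varphi_j$ converge in $L^1_{loc}$ to a smooth function $\varphi$, then $e^{-p\varphi_j}\to e^{-p\varphi}$ in $L^1_{loc}$. Applied in finitely many charts, it gives $\int e^{-p\psi_j}d\mu\to 1$. This is a contradiction, and the claim follows.

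Given $\phi$ as in the statement, put $\psi = \min_{r\in[0,1]}\phi_r$. This function is continuous, and it is $\omega$-plurisubharmonic by Kiselman's minimum principle \cite{Kis}. Clearly $\psi\leq\min(0,\phi)$. At a point where $u\geq 0$, convexity gives $\phi_r\geq 0$ for all $r$, so $\psi = 0$ there. By Lemma~\ref{geo}(b),
\[\mu(\{\psi\neq 0\})\leq\mu(\{u<0\}) = \mu_\phi(\{v<0\})\leq m.\]
The claim and \eqref{jensen} now give $pN(\phi)\leq-\int p\psi\,d\mu_\phi\leq H(\phi) + \log 2$.
\end{proof}

\begin{Definition}
A real number $s$ is \emph{admissible} for $\alpha$ if there is a constant $C_0$ such that
\[\cM_s(\phi)\geq -C_0\,(1 + N(\phi))\quad\text{for all }\phi\in\cH.\]
\end{Definition}

This does not depend on the choice of $\omega\in\alpha$. Indeed, changing $\omega$ changes $\cM_s$ by a constant, by \eqref{var}, and it changes $N$ by a bounded amount. For constants $c>0$ we have $\cM_s(c) = (s - \Sb)c$ and $N(c) = 0$, so an admissible $s$ satisfies $s\geq\Sb$.

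\begin{Proposition}\label{entropy}
Let $s$ be admissible and let $s'>s$. There are constants $A>s' - \Sb$ and $C$ with the following property. Put
\begin{equation}\label{deff}
f(x) = s' - \frac{A}{1+e^x}.
\end{equation}
Suppose that $\phi\in\cH$ and $w\in C^0(X)$ satisfy $|w - v[\phi]|\leq 1$ and
\begin{equation}\label{hyp}
\int f(w)\,d\mu_\phi = \Sb,\qquad \cM_0(\phi)\leq-\int v\,f(w)\,d\mu_\phi.
\end{equation}
Then $H(\phi)\leq C$.
\end{Proposition}
\begin{proof}
Let $b = s' - \Sb>0$, and for now let $A>b$ be arbitrary. The first condition in \eqref{hyp} says that $A\int(1+e^w)^{-1}d\mu_\phi = b$. Where $v<0$ we have $w<1$, and so $(1+e^w)^{-1}>1/4$. Thus
\begin{equation}\label{small}
\mu_\phi(\{v<0\})\leq 4b/A.
\end{equation}
Add $s'E(\phi) = s'\int v\,d\mu_\phi$ to the second condition. Since $v/(1+e^w)\leq v_+e^{1-v}\leq 1$, we get
\begin{equation}\label{upper}
\cM_{s'}(\phi)\leq A\int\frac{v}{1+e^w}\,d\mu_\phi\leq A.
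\end{equation}

Write $E$, $N$, $H$ for the values at $\phi$. By admissibility and \eqref{upper},
\[(s'-s)E = \cM_{s'}(\phi) - \cM_s(\phi)\leq A + C_0(1+N).\]
Since also $E\geq-N$, this gives $|E|\leq C_1(A+1+N)$. Using \eqref{upper} again, and Lemma~\ref{energy}(c),
\[H = \cM_{s'}(\phi) - E_\rho(\phi) - s'E\leq C_2(A+1+N).\]
The constants $C_1$ and $C_2$ do not depend on $A$.

Now take $p = 2C_2$, let $m$ be given by Lemma~\ref{key}, and fix $A>\max(b,4b/m)$. By \eqref{small} that lemma applies, so $C_2N\leq(H+1)/2$. We conclude that $H\leq 2C_2(A+1) + 1$.
\end{proof}

\section{The Equation for the Scalar Curvature}

This section is devoted to the following result.

\begin{Theorem}\label{criterion}
For any K\"ahler class $\alpha$ on a compact K\"ahler manifold, $\sigma(\alpha)$ is the infimum of the admissible numbers.
\end{Theorem}

One inequality is quick. If $S(\omega)\leq s$, use $\omega$ as the reference metric. By Lemma~\ref{geo},
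\begin{equation}\label{easy}
\cM_s(\phi)\geq-C\int u_-\,d\mu = -C\int v_-\,d\mu_\phi\geq-CN(\phi),
\end{equation}
so $s$ is admissible. For the other inequality, fix an admissible $s$ and a number $s'>s$, and let $f$ be the function from Proposition~\ref{entropy}. We will find a metric with $S<s'$. We need the following a priori estimate.

\begin{Theorem}[Chen--Cheng \cite{CC1}; see also section 3 of arXiv:1801.00656]\label{CC}
Suppose $\phi\in\cH$ satisfies $\Delta_\phi F_\phi = -k + \tr_\phi\eta$, where $k$ is a smooth function and $\eta$ is a smooth closed real $(1,1)$-form. For every $p<\infty$, the norms $\|\phi - \max\phi\|_{W^{4,p}}$ and $\|F_\phi\|_{W^{2,p}}$ are bounded in terms of $(X,\omega)$, $p$, $\|k\|_{C^0}$, $\|\eta\|_{C^0}$ and an upper bound for $H(\phi)$.
\end{Theorem}

\subsection{The fixed point problem} The function $v$ need not be smooth, so we first choose a smoothing operator. The open unit balls of $C^0(X)$ centered at smooth functions $y_i$ cover $C^0(X)$. Take a locally finite continuous partition of unity $(\chi_i)$ subordinate to this cover, and put $\Pi(y) = \sum_i\chi_i(y)y_i$. Then $\Pi(y)$ is smooth, $|\Pi(y) - y|\leq 1$, and $\Pi:C^0(X)\to C^k(X)$ is continuous for every $k$.

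Let $\mathcal B$ be the Banach space of functions $G\in C^{3,1/2}(X)$ with $\int G\,d\mu = 0$. By Yau's theorem \cite{Yau2} (see \cite[Chapter 5]{Joy} for the H\"older version), for $G\in\mathcal B$ there is a unique $\psi\in C^{5,1/2}(X)$ with
\[\omega_\psi>0,\qquad\int\psi\,d\mu = 0,\qquad\mu_\psi = \frac{e^G\mu}{\int e^G\,d\mu}.\]
The function $\psi$ depends continuously on $G$. When $G$ stays in a bounded set, $\psi$ is bounded in $C^{5,1/2}$ and $\omega_\psi$ is uniformly equivalent to $\omega$.

The function $f$ increases strictly from $s'-A<\Sb$ to $s'>\Sb$. Hence there is a unique constant $c$, depending continuously on $G$, such that
\[\phi := \psi + c,\qquad w := \Pi(v[\psi]) + c,\qquad h := f(w)\]
satisfy $\int h\,d\mu_\phi = \Sb$. Note that $|w - v[\phi]|\leq 1$. Lemma~\ref{cont} and the continuity of $\Pi$ give the following.
\begin{itemize}
\item[$(\dagger)$] If $\psi$ stays in a compact subset of $\cH^2$, then $h$ is bounded in every $C^k$.
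\end{itemize}

Fix $\lambda>0$ such that $\chi := \lambda\omega - \rho$ is positive. For $t\in[-1,1]$, let $\mathcal T(G,t)$ be the solution $G'\in\mathcal B$ of the linear equation
\begin{equation}\label{path}
\Delta_\phi G' = \begin{cases}(1+t)\lambda(n - \tr_\phi\omega), & -1\leq t\leq 0,\\[2pt] (1-t)\lambda(n - \tr_\phi\omega) - t(h + \tr_\phi\rho), & 0\leq t\leq 1.\end{cases}
\end{equation}
The right side has mean zero for $\mu_\phi$, so $G'$ exists and is unique. By $(\dagger)$ and the Schauder estimates, $\mathcal T$ is continuous and sends bounded sets to bounded subsets of $C^{5,1/2}$. It is therefore a compact map $\mathcal B\times[-1,1]\to\mathcal B$, and $\mathcal T(\cdot,-1) = 0$.

\subsection{Bounds on the fixed points}

\begin{Proposition}\label{fixed}
All solutions of $G = \mathcal T(G,t)$ with $t\in[-1,1]$ are smooth, and they form a bounded subset of $\mathcal B$.
\end{Proposition}
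\begin{proof}
The function $h$ is smooth. Applying elliptic regularity alternately to \eqref{path} and to the Monge--Amp\`ere equation shows that $G$ and $\phi$ are smooth. Note that $G - F_\phi$ is constant.

\underline{Step 1}: Suppose $t\leq 0$. Since $n - \tr_\phi\omega = \Delta_\phi\phi$, the function $F_\phi - (1+t)\lambda\phi$ is constant. A maximum point of $\phi$ is then a maximum point of $F_\phi$, and $F_\phi\leq 0$ at such a point. As $\int e^{F_\phi}d\mu = 1$, we get $F_\phi = 0$ and $G = 0$.

\underline{Step 2}: Suppose $t>0$. We bound the entropy. By \eqref{scal} and \eqref{path},
\begin{equation}\label{twisted}
-S(\omega_\phi) + (1-t)\tr_\phi\chi = -th + (1-t)\lambda n.
\end{equation}
Multiply by $v$ and integrate against $\mu_\phi$. Parts (b), (c) and (d) of Lemma~\ref{geo} give
\[\cM_0(\phi) + (1-t)E_\chi(\phi)\leq-t\int vh\,d\mu_\phi + (1-t)\lambda nE(\phi).\]
The left side equals $t\cM_0(\phi) + (1-t)\big(H(\phi) + \lambda E_\omega(\phi)\big)$. We have $H\geq 0$, and $E_\omega\geq nE$ by Lemma~\ref{energy}(a). Discarding these terms and dividing by $t$ leaves
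\[\cM_0(\phi)\leq-\int vh\,d\mu_\phi.\]
So \eqref{hyp} holds, and Proposition~\ref{entropy} bounds $H(\phi)$ independently of $t$.

\underline{Step 3}: Equation \eqref{path} has the form required by Theorem~\ref{CC}, with
\[k = th - (1-t)\lambda n,\qquad\eta = -t\rho - (1-t)\lambda\omega.\]
Both are uniformly bounded, because $s'-A<h<s'$. Hence $\psi$ is bounded in $C^{3,1/2}$ and $F_\phi$ is bounded in $C^0$. In particular $\omega_\phi$ is uniformly equivalent to $\omega$, and $\psi$ stays in a compact subset of $\cH^2$. By $(\dagger)$, the coefficients and the right side of \eqref{path} are bounded in $C^{1,1/2}$. The Schauder estimates then bound $G$ in $C^{3,1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{criterion}]
By Proposition~\ref{fixed} and the Leray--Schauder theorem \cite[Theorem 11.6]{GT}, the map $\mathcal T(\cdot,1)$ has a fixed point. At $t = 1$, equation \eqref{twisted} says that the smooth metric $\omega_\phi$ has $S(\omega_\phi) = h<s'$. Since $s'>s$ was arbitrary, $\sigma(\alpha)\leq s$.
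\end{proof}

\section{Proof of the Main Theorem}

\subsection{Positive currents and admissibility} We first treat the term $E_\rho$ on its own.

\begin{Lemma}\label{current}
Let $\tau,c\geq 0$. Suppose $\kappa + \tau\alpha$ contains a closed positive current $T$ with $nT\wedge\omega^{n-1}\geq c\,\omega^n$ as measures. Then, for $s = (n+1)\tau - c$,
\begin{equation}\label{noent}
E_\rho(\phi) + sE(\phi)\geq-C(1+N(\phi))\quad\text{for all }\phi\in\cH.
\end{equation}
\end{Lemma}
\begin{proof}
Write $T = \rho + \tau\omega + \ddb\zeta$, where $\zeta\leq 0$ is quasi-plurisubharmonic. Assume first that $\phi\geq 0$. Then $u\geq 0$, and Lemma~\ref{geo} gives
\[E_T(\phi)\geq\frac nV\int u\,T\wedge\omega^{n-1}\geq c\int u\,d\mu = cE(\phi).\]
By \eqref{ids}, we also have $E_\omega(\phi)\leq(n+1)E(\phi)$ and
\[E_\rho(\phi) = E_T(\phi) - \tau E_\omega(\phi) - \int\zeta\,d\mu_\phi + \int\zeta\,d\mu\geq-sE(\phi) + \int\zeta\,d\mu.\]
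The last integral is a finite constant. For general $\phi$, apply this inequality to $\hat\phi$ and use Lemma~\ref{energy}(d).
\end{proof}

The entropy, which is absent from \eqref{noent}, now yields a strict gain. This use of the $\alpha$-invariant is familiar from proofs of properness of the K-energy, as in \cite{SoW}.

\begin{Lemma}\label{gain}
If \eqref{noent} holds for some $s>\Sb$, then $\sigma(\alpha)<s$.
\end{Lemma}
\begin{proof}
The functionals $H$ and $J := E_\rho + \Sb E$ are unchanged by adding constants to $\phi$. Normalize $\max\phi = 0$. Then $-N\leq E\leq 0$, so $|J|\leq CN$ by Lemma~\ref{energy}(c). By \cite{Tian} there is $a>0$ for which $\int e^{-a\phi}d\mu\leq C$, and \eqref{jensen} gives $aN\leq H + C$. Hence there is $\delta\in(0,1)$ such that $H + \delta J\geq-C$ on all of $\cH$.

Put $s^* = \delta\Sb + (1-\delta)s<s$. Then, for every $\phi\in\cH$,
\[\cM_{s^*} = (H + \delta J) + (1-\delta)(E_\rho + sE)\geq-C(1+N).\]
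Theorem~\ref{criterion} gives $\sigma(\alpha)\leq s^*$.
\end{proof}

It remains to choose $T$. The next lemma is a weak form of Boucksom's singular Calabi--Yau theorem \cite{Bou}; we include the short proof.

\begin{Lemma}\label{volume}
Suppose $K_X$ is pseudoeffective, and put $\nu = 2\pi(\vol(K_X)/V)^{1/n}$. There is a closed positive current $T\in\kappa$ with $T\wedge\omega^{n-1}\geq\nu\,\omega^n$. In particular $\Sb\leq-n\nu$. If equality holds, then $\kappa = \nu\alpha$.
\end{Lemma}
\begin{proof}
If $\nu = 0$, take any closed positive current $T\in\kappa$. Equality means that $T$ has mass zero, and then $\kappa = 0$.

Suppose $\nu>0$. Then $X$ is K\"ahler and Moishezon, hence projective. Let $0<\delta<1$. Fujita's approximation theorem \cite[Theorem 11.4.4]{Laz} gives a smooth projective modification $\pi:Y\to X$ and a decomposition $\pi^*\kappa = \beta + [D]$, where $D$ is an effective $\mathbb R$-divisor and $\beta$ is a K\"ahler class with $\beta^n>(1-\delta)^n\nu^nV$. By Yau's theorem there is a K\"ahler form $\eta\in\beta$ with $\eta^n\geq(1-\delta)^n\nu^n\pi^*\omega^n$. Let $T_\delta\in\kappa$ be the pushforward of the positive current $\eta + [D]$.

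Let $\gamma$ be any smooth positive $(1,1)$-form, not necessarily closed, with $\gamma^n = \omega^n$. The arithmetic--geometric mean inequality on the set where $\pi$ is an isomorphism gives $T_\delta\wedge\gamma^{n-1}\geq(1-\delta)\nu\,\omega^n$. The currents $T_\delta$ have constant mass, so along a sequence $\delta\to 0$ they converge to a closed positive current $T\in\kappa$. For all $\gamma$ as above,
\begin{equation}\label{amgm}
T\wedge\gamma^{n-1}\geq\nu\,\omega^n.
\end{equation}
The choice $\gamma = \omega$ proves the first assertion, and integration gives $\Sb\leq-n\nu$.

If $\Sb = -n\nu$, then $T\wedge\omega^{n-1} = \nu\,\omega^n$. By \eqref{amgm}, the form $\omega$ minimizes $\int T\wedge\gamma^{n-1}$ among all such $\gamma$. The first variation gives $\int T\wedge\xi\wedge\omega^{n-2} = 0$ for every smooth trace-free $(1,1)$-form $\xi$. So both the trace and the trace-free part of $T - \nu\omega$ vanish, and $\kappa = \nu\alpha$.
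\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $T$ and $\nu$ be as in Lemma~\ref{volume}. If $\Sb = -n\nu$, then $\kappa = \nu\alpha$ with $\nu\geq 0$, and $\alpha$ contains a K\"ahler--Einstein metric by \cite{Aub2}, \cite{Yau2}. Otherwise $\Sb<-n\nu$. Lemma~\ref{current}, with $\tau = 0$ and $c = n\nu$, gives \eqref{noent} for $s = -n\nu$. By Lemma~\ref{gain} we have $\sigma(\alpha)<-n\nu$, which is \eqref{mainbound}. For the last assertion, note that when $K_X$ is pseudoeffective and $c_1(X)\neq 0$, a K\"ahler--Einstein metric has negative scalar curvature.
\end{proof}

\subsection{Proof of Theorem~\ref{bir}} If $X$ is not uniruled, then neither is $Y$, so $K_Y$ is pseudoeffective by \cite{BDPP}. Thus (1) implies (3) by Theorem~\ref{main}, and clearly (3) implies (2).

Suppose $X$ is uniruled. By \cite{BCHM} it is birational to a Mori fiber space $g:X'\to Z$. Let $B$ be ample on $Z$ and let $d = \dim Z<n$. For large $m$ the divisor $P = -K_{X'} + mg^*B$ is ample, and
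\[K_{X'}\cdot P^{n-1} = -\tbinom{n-1}{d}m^d\,(-K_{X'})^{n-d}\cdot(g^*B)^d + O(m^{d-1})<0.\]
On a projective resolution $q:Y\to X'$ we have $K_Y\cdot(q^*P)^{n-1} = K_{X'}\cdot P^{n-1}$. So K\"ahler classes near $q^*P$ have positive total scalar curvature, and (2) implies (1).

In the formula for the supremum, the inequality $\leq$ follows from Theorem~\ref{main} and the birational invariance of $\vol(K_X)$. For the reverse inequality, let $B$ be a smooth very ample divisor on $X$ and let $t\in(0,1)$ be rational. The divisor $K_X + tB$ is big. By \cite{BCHM} the pair $(X,tB)$ has a log terminal model $(X',tB')$, on which $P = K_{X'} + tB'$ is nef and $P^n = \vol(K_X + tB)$. On a projective resolution $q:Y\to X'$,
\[K_Y\cdot(q^*P)^{n-1} = K_{X'}\cdot P^{n-1}\leq P^n,\]
because $B'$ is effective. Let K\"ahler classes $\beta$ tend to $q^*P$, and use $\sigma(\beta)\geq\Sb(\beta)$. This shows that the supremum is at least $-2\pi n\vol(K_X + tB)^{1/n}$. Finally let $t\to 0$ and use the continuity of the volume. \qed

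\subsection{Proof of Theorem~\ref{flex}} For (1), use the given $\omega$ as the reference metric and put $e = \int(S(\omega) - s)_+\,d\mu$. By Lemma~\ref{geo}, we have $u_+\leq\phi_+$ and $\int u_-\,d\mu\leq N(\phi)$, and therefore
\[\cM_s(\phi)\geq\int u\,(s - S(\omega))\,d\mu\geq-e\max_X\phi_+ - CN(\phi).\]
Lemma~\ref{energy}(b) now gives $\cM_s + (n+1)eE\geq-C(1+N)$. So $s + (n+1)e$ is admissible, and Theorem~\ref{criterion} applies.

For (2), pseudoeffectivity gives $\Sb\leq n\tau<(n+1)\tau$. Apply Lemma~\ref{current} with $c = 0$, and then Lemma~\ref{gain}.

For (3), let $s>\sigma(\alpha)$ and choose $\omega\in\alpha$ with $S(\omega)<s$. Let $\eta\in\beta$ be a K\"ahler form, and put $\omega_\epsilon = \pi^*\omega + \epsilon\eta$ for $0<\epsilon\leq 1$. This is the metric induced from $\omega\oplus\epsilon\eta$ by the embedding $(\pi,\mathrm{id}):Y\to X\times Y$. Bisectional curvature decreases in complex submanifolds. So for $(1,0)$-vectors $\xi,\xi'$ on $Y$,
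\[Rm_{\omega_\epsilon}(\xi,\overline\xi,\xi',\overline{\xi'})\leq C|\pi_*\xi|_\omega^2|\pi_*\xi'|_\omega^2 + C\epsilon|\xi|_\eta^2|\xi'|_\eta^2\leq C|\xi|_\eta^2|\xi'|_{\omega_\epsilon}^2,\]
with $C$ independent of $\epsilon$. Tracing in $\xi'$ gives $\Ric(\omega_\epsilon)\leq C\eta$. Since also $\omega_\epsilon\leq C\eta$, we obtain
\[0\leq(S(\omega_\epsilon) - s)_+\,\omega_\epsilon^n\leq C\eta^n.\]
Away from the critical set of $\pi$, which has measure zero, $S(\omega_\epsilon)$ tends to $\pi^*S(\omega)<s$. By dominated convergence, $\int(S(\omega_\epsilon) - s)_+\omega_\epsilon^n\to 0$, while $\int\omega_\epsilon^n\to(\deg\pi)\,\alpha^n>0$. Part (1) gives $\limsup\sigma([\omega_\epsilon])\leq s$, and we let $s$ decrease to $\sigma(\alpha)$. \qed

\section{Uniruled Manifolds and Further Discussion}

\subsection{K\"ahler Surfaces} Yau \cite{Yau1} showed that a K\"ahler surface of Kodaira dimension $-\infty$ has a class of positive total scalar curvature. Together with Theorem~\ref{main}, this gives a counterpart to the classification in \cite{Bro}, with no need to change the birational model.

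\begin{Corollary}
A compact K\"ahler surface has nonnegative Kodaira dimension if and only if each of its K\"ahler classes contains a metric of nonpositive scalar curvature. Each class contains a metric of negative scalar curvature if and only if, in addition, $c_1\neq 0$ in real cohomology.
\end{Corollary}

On ruled surfaces, negative total scalar curvature is not enough, even if one is free to change the class. So the negative-sign case of \cite[Question 7.6]{Bro} does need a hypothesis. The surfaces below are standard test cases for extremal metrics \cite{TF}, and the obstruction is of Futaki type.

\begin{Proposition}
Let $L$ be a line bundle of degree $d$ on a curve $\Sigma$ of genus $g\geq 2$, with $g-1\leq d<2g-2$. Then $X = \mathbb P(\mathcal O\oplus L)$ has K\"ahler classes of negative total scalar curvature, but no K\"ahler metric of negative scalar curvature.
\end{Proposition}
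\begin{proof}
We use the Calabi ansatz, as in \cite{HS}. Let $\omega_\Sigma$ have constant scalar curvature $k = (2-2g)/d$ and area $2\pi d$. Let $t$ be the logarithm of the squared fiber norm on $L^{-1}$, chosen so that $\ddb t = \omega_\Sigma$. In any K\"ahler class, the zero and infinity sections have areas $2\pi da$ and $2\pi db$ with $0<a<b$, and these areas determine the class. It is represented by a metric $\omega'$ equal to $\ddb U(t)$ away from the two sections, whose moment map $x = U'(t)$ has range $[a,b]$. Write $xU''(t) = Q(x)$. Then
\[Q(a) = Q(b) = 0,\qquad Q'(a) = a,\qquad Q'(b) = -b,\qquad S(\omega') = \frac{k - Q''(x)}{x},\]
and $x$ pushes $\omega'^2$ forward to a positive multiple of $x\,dx$. Integration by parts gives
\[\int_a^b S(\omega')\,x\,dx = k(b-a) + a + b,\]
\[\int_a^b(x-a)S(\omega')\,x\,dx = (b-a)\Big(b - \frac{g-1}{d}(b-a)\Big).\]
Since $k<-1$, the first integral is negative when $a/b$ is small. Since $d\geq g-1$, the second is always positive.

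Suppose some metric $\omega$ has $S(\omega)\leq s<0$, and use it as the reference metric. By \eqref{easy}, $\cM_s\geq 0$ on nonnegative potentials. Write the metric $\omega'$ in its class as $\omega_\psi$ with $\psi\geq 0$, and let $\Phi_r$ be the fiberwise dilation $t\mapsto t+r$. For $r\geq 0$ the metric $\Phi_r^*\omega'$ has the nonnegative potential
\[\psi_r = \psi + \int_0^r(x-a)\circ\Phi_{r'}\,dr'.\]
By \eqref{var}, the derivative of $\cM_s(\psi_r)$ is the constant $\int(x-a)(s - S(\omega'))\,d\mu_\psi$, which is negative. So $\cM_s(\psi_r)\to-\infty$, a contradiction.
\end{proof}

\subsection{Higher Dimensions and Further Questions} Brown also asked whether a Gauduchon metric with total Chern scalar curvature of a given sign forces a K\"ahler metric with total scalar curvature of that sign \cite[Question 7.5]{Bro}. Z. Sha and J. Wang \cite{SW2} disproved this for the positive sign. It fails for the negative sign as well.

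\begin{Proposition}
Let $\Sigma$ be a curve of genus two and $L = \mathcal O(p)$ for a point $p\in\Sigma$. The threefold $X = \mathbb P(\mathcal O\oplus L\oplus L)$ of one-dimensional quotients has a Gauduchon metric of negative total Chern scalar curvature, but all its K\"ahler metrics have positive total scalar curvature.
\end{Proposition}
\begin{proof}
Let $\xi = c_1(\mathcal O_X(1))$ and let $\mathfrak f$ be the class of a fiber. These span $H^2(X,\mathbb R)$, and
\[\xi^3 = 2,\qquad\xi^2\cdot\mathfrak f = 1,\qquad\mathfrak f^2 = 0,\qquad c_1(X) = 3\xi - 4\mathfrak f.\]
A K\"ahler class $x\xi + y\mathfrak f$ has $x,y>0$, as one sees by pairing it with a line in a fiber and with the section given by the quotient $\mathcal O$. Hence $c_1(X)\cdot(x\xi + y\mathfrak f)^2 = 2x^2 + 6xy>0$.

On the other hand, the sections given by surjections $\mathcal O\oplus L\oplus L\to L$ cover a dense open subset of $X$, and $c_1(X)$ has degree $3-4<0$ on them. So $-K_X$ is not pseudoeffective. By Lamari's criterion \cite{Lam} (see also \cite{Yang}), some Gauduchon metric has negative total Chern scalar curvature.
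\end{proof}

We do not obtain a classification of the uniruled manifolds with negative scalar curvature, beyond the criterion of Theorem~\ref{criterion}. We close with three questions that our arguments leave open.

When $X$ is not of general type, the negative upper bound in Theorem~\ref{main} comes from Lemma~\ref{gain} and depends on the $\alpha$-invariant of the class.

\begin{Question}
Is there $c_n>0$ such that $\sigma(\alpha)\leq c_n\Sb(\alpha)$ for every K\"ahler class on every non-uniruled $n$-fold?
\end{Question}

The space of Riemannian metrics of negative scalar curvature is contractible in dimension at least three \cite{Loh}. So is the space of positive scalar curvature metrics in a K\"ahler class, when it is nonempty \cite{Sha}.

\begin{Question}
Is the space of negative scalar curvature metrics in a K\"ahler class contractible whenever it is nonempty?
\end{Question}

Finally, the examples of \cite{SW2} show that condition (2) of Theorem~\ref{bir} cannot be tested on $X$ alone when $n\geq 3$. We do not know whether the same is true of condition (3).

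\begin{Question}
Is there a uniruled manifold on which every K\"ahler class contains a metric of negative scalar curvature?
\end{Question}

\end{document}
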